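\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\renewcommand{\H}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\nub}{nub}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\St}{St}

\newtheorem{The}{Theorem}[section]
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{fact}[The]{Fact}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\begin{document}
\title[Gelfand pairs and uniform admissibility]{Gelfand pairs, Cartan decompositions and uniform admissibility of totally disconnected groups}
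\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compactly generated totally disconnected locally compact group with a Gelfand pair is uniformly admissible, hence of type~I. Houdayer and Morando recently obtained this conclusion for boundary two-transitive groups acting on trees. We also determine all compactly generated uniformly admissible groups: they are exactly the groups with a Cartan decomposition $G=CAC$, where $C$ is compact and $A$ is an undistorted closed subgroup which is compact-by-$\zz^d$. In particular, they have a cocompact amenable subgroup.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Since the work of Harish-Chandra and Godement \cite{Go52}, a standard way to show that a group is of type~I has been to bound the multiplicities with which representations of a compact subgroup occur in its irreducible representations. For a totally disconnected locally compact (tdlc) group $G$, this leads to the following notion. The group $G$ is \emph{uniformly admissible} if, for every compact open subgroup $V\leq G$,
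$$\sup_\pi\dim\pi^V<\infty,$$
where $\pi$ ranges over the irreducible unitary representations and $\pi^V$ is the space of $V$-fixed vectors. Such a group is CCR, and therefore of type~I. By Thoma's theorem \cite{Th64}, the discrete examples are the virtually abelian groups.

The main nondiscrete examples come from two sources. Bernstein \cite{Be74} proved uniform admissibility for reductive groups over non-Archimedean local fields, and his method extends to closely related groups, such as quasi-reductive ones \cite{So18}. For groups acting on trees, the work of Olshanskii \cite{Ol77} led to Nebbia's conjecture \cite{Ne99}. After partial results, notably by Semal \cite{Se24}, it was settled by Houdayer and Morando \cite[Theorem~A]{HM26}: a closed group acting minimally on a locally finite tree, and two-transitively on its boundary, is uniformly admissible. Bernstein relies on the algebraic structure of congruence subgroups. Houdayer and Morando rely on an amalgamated free product decomposition, which is particular to trees.

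In both families there is a compact subgroup $K$ such that $(G,K)$ is a \emph{Gelfand pair}, meaning that the convolution algebra $\mathrm C_c(K\backslash G/K)$ is commutative. This amounts to the single bound $\dim\pi^K\leq1$, and on its face says nothing about representations without $K$-fixed vectors. Our first result shows that it controls all representations. Throughout, tdlc groups are second countable.

\begin{mainthm}\label{thm:A}
Let $G$ be a compactly generated tdlc group with a compact subgroup $K$ such that $(G,K)$ is a Gelfand pair. Then $G$ is uniformly admissible. In particular, $G$ is \textup{CCR} and of type~\textup{I}.
\end{mainthm}

Neither hypothesis on $G$ can be removed. An infinite discrete extraspecial $2$-group forms a Gelfand pair with its center. So does the central extension of $\zz^2$ by the circle defined by an irrational rotation. Neither group is of type~I. The closest earlier results on general Gelfand pairs are due to Monod. He proved that they have a cocompact amenable subgroup \cite{Mo20}, that the finitely generated ones are virtually abelian, and that discrete ones need not be of type~I \cite[Appendix~A]{Mo26}.

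The proof goes through a structural property which turns out to be necessary as well. By a \emph{flat} we mean a closed subgroup $A\leq G$ with a compact open normal subgroup $A_0$ such that $A/A_0\cong\zz^d$ for some $d\geq0$. A \emph{Cartan decomposition} of a compactly generated group $G$ is an equality
$$G=CAC,$$
where $C$ is a compact set and $A$ is a flat which is undistorted, that is, quasi-isometrically embedded for the word metrics.

\begin{mainthm}\label{thm:B}
For a compactly generated tdlc group $G$, the following conditions are equivalent.
\begin{enumerate}[\rm (i)]
\item The group $G$ is uniformly admissible.
\item The group $G$ has a Cartan decomposition.
\end{enumerate}
When they hold, every irreducible smooth representation of $G$ is admissible, and $G$ has a cocompact amenable subgroup.
\end{mainthm}

For finitely generated discrete groups, (ii) says that $G$ is virtually abelian, so Theorem~\ref{thm:B} is a tdlc analogue of Thoma's theorem. Caprace, Kalantar and Monod conjectured that every type~I group has a cocompact amenable subgroup \cite[Conjecture~A]{CKM23}, and proved this for hyperbolic groups with a uniform lattice. Theorem~\ref{thm:B} confirms it for all compactly generated uniformly admissible groups.

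\begin{maincor}\label{cor:C}
The following groups are uniformly admissible.
\begin{enumerate}[\rm (i)]
\item \textup{(Houdayer--Morando)} Closed groups acting minimally on a locally finite tree and two-transitively on its boundary.
\item Tdlc groups acting continuously, properly and strongly transitively on a locally finite Euclidean building, of any dimension and possibly reducible.
\end{enumerate}
\end{maincor}

Our bounds are not explicit, so we do not recover the constant of \cite[Theorem~4.1]{HM26}. We also do not decide whether every compactly generated CCR tdlc group is uniformly admissible.

\subsection*{Outline of the proof}
Willis's theory attaches to each $b\in G$ a parabolic subgroup $P_b$ and a Levi quotient $L_b$. Section~\ref{sec:par} produces a Cartan decomposition from three conditions: the $P_b$ are uniformly cocompact, the hypothesis on $G$ passes to the $L_b$, and the uniscalar case is known. Section~\ref{sec:gel} verifies these conditions for Gelfand pairs. In Section~\ref{sec:adm}, a Cartan decomposition is used to cover each Hecke algebra by finitely many commutative pieces, which gives uniform admissibility. Section~\ref{sec:conv} verifies the three conditions for uniformly admissible groups and concludes.

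\subsection*{Origins of the arguments}
The use of polynomial identities is due to Kaplansky and Godement \cite{Go52}, and also appears in \cite{FR19,HM26}. The final dimension count in Section~\ref{sec:adm} is Bernstein's. Lemma~\ref{lem:martin} adapts arguments of Furstenberg \cite{Fu65} and Margulis \cite{Ma66} on minimal positive eigenfunctions. Lemma~\ref{lem:closing} is a variant of the shadowing argument in \cite{CRW14}. Lemma~\ref{lem:norm} combines Herz's majorization principle with a norm computation in the style of \cite{SoW90}. Lemma~\ref{lem:transfer}(ii) is modeled on the positive elements of Bushnell and Kutzko \cite{BK98}.

\section{Preliminaries}

\subsection{Hecke algebras and polynomial identities}
We multiply compactly supported measures on $G$ by convolution and identify $g\in G$ with its Dirac mass. For a compact subgroup $V$, its Haar probability measure is $e_V$. The $*$-algebra of compactly supported measures that are bi-invariant under some open subgroup is $\H$. For $V$ compact open, put $\H_V=e_V\H e_V$.

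When $G$ is compactly generated, $K$ denotes a compact open subgroup and $S=KSK\ni1$ a compact symmetric generating set. We let $\mu\in\H_K$ be a symmetric probability measure with support $S$.

The simple $\H_V$-modules are the nonzero spaces $\pi^V$ with $\pi$ irreducible and smooth. As $\H_V$ has countable dimension, they satisfy Schur's lemma, and by Amitsur's theorem the Jacobson radical of any quotient of $\H_V$ is nil \cite[Chapter~9]{MR01}. If $x$ is an operator on a pre-Hilbert space and $x^*x$ is nilpotent, then $x=0$. Hence:
\begin{equation}\label{eq:semi}
\text{the image of $\H_V$ in a $*$-representation is semiprimitive.}
\end{equation}
Let $\St_{2m}$ be the standard polynomial of degree $2m$. By the Amitsur--Levitzki theorem, it vanishes on $\mathrm M_k(\cc)$ if and only if $k\leq m$.

\begin{Lem}[see \cite{FR19}]\label{lem:pi}
For $V$ compact open and $m\geq1$, the following are equivalent:
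\begin{enumerate}[\rm (i)]
\item $\dim\pi^V\leq m$ for all irreducible unitary $\pi$;
\item $\dim\pi^V\leq m$ for all irreducible smooth $\pi$;
\item $\St_{2m}$ vanishes on $\H_V$.
\end{enumerate}
\end{Lem}

\begin{proof}
Each of the two families of modules $\pi^V$ separates the points of $\H_V$: the first by the Gelfand--Raikov theorem, the second by \eqref{eq:semi}. The algebra $\H_V$ acts densely on each $\pi^V$, by the density theorem of Kaplansky or of Jacobson. The Amitsur--Levitzki theorem concludes.
\end{proof}

\begin{fact}\label{fact:alg}
\leavevmode
\begin{enumerate}[\rm (i)]
\item \textup{(Bernstein--Kazhdan, \cite[4.10]{BZ76})} A commutative subalgebra of $\mathrm M_n(\cc)$ generated by $1$ and $l\geq1$ elements has dimension at most $n^{2-2^{1-l}}$.
\item \textup{(Razmyslov, \cite[13.5.11]{MR01})} For each $k\geq1$ there is a multilinear polynomial $f_k(x_1,\ldots,x_{k^2};y_1,\ldots,y_r)$, alternating in the $x_i$, whose values on $\mathrm M_k(\cc)$ are scalar and not all zero.
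\end{enumerate}
\end{fact}

Being alternating, $f_k$ vanishes on $\mathrm M_j(\cc)$ for $j<k$, and on $\mathrm M_k(\cc)$ it satisfies
\begin{equation}\label{eq:trace}
\sum_i f_k(x_1,\ldots,zx_i,\ldots,x_{k^2};y)=k\Tr(z)f_k(x;y).
\end{equation}

\subsection{Tidy subgroups and parabolic subgroups}
Fix $b\in G$ and let $\alpha(x)=bxb^{-1}$. For a compact open subgroup $U$, put
$$U_\pm=\bigcap_{n\geq0}\alpha^{\pm n}(U),\qquad U_0=U_+\cap U_-,\qquad U_{\pm\pm}=\bigcup_{n\geq0}\alpha^{\pm n}(U_\pm).$$
The subgroup $U$ is \emph{tidy above} for $b$ if $U=U_+U_-$, and \emph{tidy} if in addition $U_{++}$ and $U_{--}$ are closed. We put $s(b)=\min_U|UbU/U|$; this is Willis's scale of $b^{-1}$. The group $G$ is \emph{uniscalar} if each element normalizes a compact open subgroup, or equivalently if $s=1$. Closed subgroups of a uniscalar group are unimodular. Define
$$P_b=\{x\mid(\alpha^n(x))_{n\geq0}\text{ is bounded}\},\qquad\con(b)=\{x\mid\alpha^n(x)\to1\},$$
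$$M_b=P_b\cap P_{b^{-1}},\qquad N_b=\overline{\con(b)},$$
and let $\nub(b)$ be the intersection of the tidy subgroups.

\begin{fact}[\cite{Wi94,Wi01,Mo02,BW04,Wi15}]\label{fact:tidy}
\leavevmode
\begin{enumerate}[\rm (i)]
\item $U$ is tidy if and only if $|UbU/U|=s(b)$. In that case $(UbU)^n=Ub^nU$ for $n\geq1$, and $s(b^{-1})=[U_+:\alpha^{-1}(U_+)]$. The intersection of two tidy subgroups is tidy. For any compact open subgroup $V$, we have $s(b)=\lim|Vb^nV/V|^{1/n}$.
\item $P_b$ is a closed subgroup, $\con(b)$ is normal in $P_b$, and $P_b=M_b\con(b)$. If $U$ is tidy, then $P_b\cap U=U_-$, $M_b\cap U=U_0$ and $U_{--}=U_0N_b$.
\item $\nub(b)$ lies in $N_b$ and has no proper open $\alpha$-invariant subgroup. A compact open subgroup is tidy if and only if it is tidy above and contains $\nub(b)$. For any compact open $V$, the subgroup $\bigcap_{i=0}^n\alpha^i(V)$ is tidy above for large $n$.
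\end{enumerate}
\end{fact}

We put $L_b=P_b/N_b$, and drop the index $b$ when it is clear. The following consequences will be used freely.
\begin{itemize}
\item The map $M\to L$ is onto with compact kernel, hence proper.
\item For $U$ tidy, $\alpha$ has finite orbits on the discrete set $M/U_0=P/U_{--}$.
\item By compactness, for every compact open subgroup $O$ there is a tidy $U\subset O\nub(b)$. So the subgroups $U_{--}/N$ form a basis of identity neighborhoods in $L$.
\item If $b$ normalizes a compact open subgroup, then $P=M$ is open.
\end{itemize}

\begin{fact}[{\cite{Wi04}, \cite[Theorems~2.6 and~4.9]{SW13}}]\label{fact:flat}
Let $A\leq G$ be a flat. Some compact open subgroup is tidy for all elements of $A$. There are finitely many homomorphisms $\rho_j:A\to\zz$ and integers $s_j\geq2$ such that $s(a)=\prod_js_j^{\max(\rho_j(a),0)}$ for all $a\in A$.
\end{fact}

\begin{Lem}\label{lem:closing}
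Let $U$ be tidy for $b$, let $x\in G$ and let $n\geq1$.
\begin{enumerate}[\rm (i)]
\item If $\alpha^n(x)\in xU_{--}$, then $x\in P$.
\item If $\alpha^{-n}(Ux)$ meets $UxU_{--}$, then $x\in UP$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $\gamma=\alpha^n$. Each element of $U_{--}$ lies in a compact subgroup $\alpha^{-k}(U_-)$, which $\gamma$ maps into itself. This gives (i).

For (ii), after multiplying $x$ on the left by an element of $U$, we have $\gamma^{-1}(x)=wxv$ with $w\in U$ and $v\in U_{--}$. For $w_0\in U$ we get $\gamma^j(w_0x)=w_jxv_j$, where
$$w_{j+1}=\gamma(w_jw^{-1}),\qquad v_{j+1}=\gamma(v^{-1}v_j),\qquad v_0=1.$$
The sequence $(v_j)$ is bounded. Suppose that $w_0,\ldots,w_J\in U$, and choose $u\in U_+$ with $uw_Jw^{-1}\in U_-$. Replacing $w_0$ by $\gamma^{-J}(u)w_0$ replaces $w_j$ by $\gamma^{j-J}(u)w_j$, after which $w_0,\ldots,w_{J+1}\in U$. By induction and compactness, some $w_0$ has $w_j\in U$ for all $j$. Then $w_0x\in P$.
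\end{proof}

\section{From cocompact parabolic subgroups to Cartan decompositions}\label{sec:par}

This section establishes the criterion behind both of our structural results.

\begin{The}\label{thm:crit}
Let $\mathfrak C$ be a class of compactly generated tdlc groups. Assume that every $G\in\mathfrak C$ has the following properties.
\begin{enumerate}[\rm (P1)]
\item There is a compact set $D$ with $G=P_bD$ for all $b\in G$.
\item $L_b\in\mathfrak C$ for all $b\in G$.
\item If $G$ is uniscalar, then it has an open flat of finite index.
\end{enumerate}
Then every $G\in\mathfrak C$ has a Cartan decomposition and a cocompact amenable subgroup.
\end{The}

\subsection{Opposite parabolic subgroups}

\begin{Lem}\label{lem:cartan}
If $P=P_b$ and $P^-=P_{b^{-1}}$ are cocompact, then $G=CM_bC$ for some compact set $C$.
\end{Lem}

\begin{proof}
Let $K$ be a compact open subgroup. It has finitely many orbits on $G/P$ and on $G/P^-$. Choose $K$-invariant probability measures $\nu$ and $\nu^-$ of full support on these spaces. Let $\mathcal O\subset G/P\times G/P^-$ be the $G$-orbit of $o=(P,P^-)$. The stabilizer of $o$ is $M_b$. Since $P^-P$ contains a tidy subgroup, each slice $\{\xi\mid(\xi,\eta)\in\mathcal O\}$ has nonempty interior. By $K$-invariance, the $\nu$-measures of these slices are at least some $\theta>0$.

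For a compact set $C=KC$, put $\Omega=Co$. Take $C$ so large that every slice of $\mathcal O\setminus\Omega$, in either direction, has measure less than $\theta/2$. This is possible since there are finitely many slices up to $K$.

Let $g\in G$ and consider the measure $\nu\otimes g\nu^-$. It gives mass at least $\theta$ to $\mathcal O$. Integrating first in $\xi$, it gives mass less than $\theta/2$ to $\mathcal O\setminus\Omega$. Integrating first in $\eta$, it gives mass less than $\theta/2$ to $\mathcal O\setminus g\Omega=g(\mathcal O\setminus\Omega)$. So $\Omega$ meets $g\Omega$, which means that $g\in CM_bC^{-1}$.
\end{proof}

\subsection{Uniscalar Levi quotients}
For a closed cocompact subgroup $P$ of a compactly generated group $G$, let $r(P)$ be the norm of $\mu$ in the quasi-regular representation $\mathrm L^2(G/P)$.

\begin{Lem}\label{lem:norm}
\leavevmode
\begin{enumerate}[\rm (i)]
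\item For each $n$, the function $r$ takes finitely many values on the subgroups $P$ with $|K\backslash G/P|\leq n$.
\item If $P'\leq P$ are closed and cocompact, then $r(P')\leq r(P)$. Equality holds if and only if $P/P'$ has a $P$-invariant probability measure.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) View $\mathrm L^2(G/P)$ as a space of half-densities. Its $K$-fixed vectors have the orthonormal basis $(\sqrt{\nu_x})_x$, where $\nu_x$ is the invariant probability measure on the $K$-orbit $x$. Fix an open subgroup $V$ contained in $gKg^{-1}$ for all $g\in S$. For such $g$,
$$\langle g\sqrt{\nu_x},\sqrt{\nu_y}\rangle=\sum_{z\in V\backslash G/P}\sqrt{(g\nu_x)(z)\,\nu_y(z)}.$$
The number of terms is bounded, and the masses are rational with bounded denominators. So there are finitely many possibilities for the matrix of $\mu$.

(ii) The matrix of $\mu$ is symmetric, nonnegative and irreducible, so its norm is its Perron--Frobenius eigenvalue. Write $\mathrm L^2(G/P')=\operatorname{Ind}_P^G\mathrm L^2(P/P')$, and let $f:G\to\mathrm L^2(P/P')$ be a unit Perron--Frobenius vector. Its pointwise norm $|f|$ lies in $\mathrm L^2(G/P)$, and
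$$r(P')=\langle\mu f,f\rangle\leq\langle\mu|f|,|f|\rangle\leq r(P).$$
If equality holds, then $|f|$ is a Perron--Frobenius vector, so it vanishes nowhere. Moreover $f(gx)$ is a positive multiple of $f(x)$ for all $x\in G$ and $g\in S$, hence for all $g\in G$. Thus $f(1)$ is $P$-invariant, and $f(1)^2$ is an invariant finite measure. Conversely, an invariant probability measure embeds $\mathrm L^2(G/P)$ in $\mathrm L^2(G/P')$.
\end{proof}

\begin{Prop}\label{prop:levi}
If $G\in\mathfrak C$, then $L_b$ is uniscalar for some $b\in G$.
\end{Prop}

\begin{proof}
By (P1) and Lemma~\ref{lem:norm}(i), we can choose $b$ minimizing $r(P_b)$. Let $U$ be tidy for $b$, and denote images in $L$ by a bar. Suppose that $L$ is not uniscalar, and pick $x\in M$ with $s(\bar x^{-1})>1$. Put $y=b^nx$, where $n$ is large and divisible. We show that $r(P_y)<r(P)$. Let $C\subset M$ be a compact set containing all $\alpha^j(x^{\pm1})$, $j\in\zz$.

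\smallskip\noindent\textbf{Step 1.} \emph{We have $s(\bar y^{-1})>1$.} Let $W\leq L$ be tidy for $\bar x$. The element $\bar b$ normalizes arbitrarily small compact open subgroups of $L$ and has finite orbits on their cosets. So for divisible $n$, the element $\bar b^n$ normalizes $W$ and commutes with $\bar x$ modulo $W$. Then $W\bar y^{-j}W=\bar b^{-nj}W\bar x^{-j}W$ for $j\geq1$, and Fact~\ref{fact:tidy}(i) gives $s(\bar y^{-1})=s(\bar x^{-1})$.

\smallskip\noindent\textbf{Step 2.} \emph{$P'=P\cap P_y$ is the preimage of $P_{\bar y}\leq L$.} The compact open subgroups $\alpha^j(N\cap U)$, $j\in\zz$, exhaust $N$. For large $n$, every element of $C$ conjugates $N\cap U$ into $\alpha^{-n}(N\cap U)$. Then $y$ conjugates each $\alpha^j(N\cap U)$ into itself, so $N\leq P_y$. The claim follows because $M\to L$ is proper and onto. By (P2) and (P1), $P'$ is cocompact.

\smallskip\noindent\textbf{Step 3.} \emph{$P'$ is open in $P_y$.} The sets $\Omega_j=b^{-j}UP/P$ form a decreasing basis of neighborhoods of the base point $o\in G/P$. For large $n$ we have $C\Omega_n\subset\Omega_1$, so
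$$y^{-1}\Omega_j=b^{-j}\alpha^j(x^{-1})\Omega_n\subset\Omega_{j+1}.$$
By Fact~\ref{fact:tidy}(ii), $P_y$ has a compact open subgroup $E$ with $yEy^{-1}\subset E$. The subgroup $E\cap y^{-j}Uy^j$ has index at most $[E:E\cap U]$ in $E$, and it maps $o$ into $y^{-j}\Omega_0\subset\Omega_j$. So the decreasing sets $\{g\in E\mid go\in\Omega_j\}$ have Haar measure bounded below. Their intersection $E\cap P$ has positive measure, so it is open in $E$.

\smallskip
By Steps 2 and 3, $P'$ has finite index in $P_y$, so $r(P_y)=r(P')$. Let $W'\leq L$ be tidy for $\bar y$. By Step~1, $\bar y^{-1}$ maps the compact open subset $W'P_{\bar y}/P_{\bar y}$ of $L/P_{\bar y}=P/P'$ onto a proper subset of itself. An invariant probability measure on $P/P'$ would have full support, so there is none. Hence $r(P')<r(P)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Take $b$ as in Proposition~\ref{prop:levi}. By (P2) and (P3), $L$ has an open flat of finite index. Its preimage $A$ in $M$ is a flat of finite index. Lemma~\ref{lem:cartan} gives $G=CAC$ for some compact $C$. The composition $A\to P\to L$ is a quasi-isometry, so $A$ is undistorted in $P$. As $P$ is cocompact, $A$ is undistorted in $G$. Finally, $AN$ has finite index in $P$, and it is amenable because $N$ is an increasing union of compact subgroups.
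\end{proof}

\subsection{Commensurated flats}
The next lemma serves to verify (P3). Its hypothesis holds for any elements of a uniscalar group satisfying (P1).

\begin{Lem}\label{lem:comm}
Let $b_1,\ldots,b_r\in G$ be such that each $M_{b_i}$ is open of finite index. Then there is an open flat $H$, commensurated by $G$, which contains a positive power of each $b_i$.
\end{Lem}

\begin{proof}
Let $G_1\leq\bigcap_iM_{b_i}$ be open, normal and of finite index in $G$. Add to the list the conjugates of the $b_i$ by representatives of $G/G_1$. We may replace all the $b_i$ by their $n$th powers at any time, so assume $b_i\in G_1$. Each $b_i$ normalizes a compact open subgroup $U_i\leq G_1$. Conjugation by $b_i$ has finite orbits on $G_1/V$ for every compact open $V\leq G_1$ that it normalizes.

The normal cores of the $U_i$ in $G_1$ generate a compact subgroup. Let $W\leq G_1$ be a compact open subgroup containing it. A finite intersection of $G_1$-conjugates of $U_i$ lies in $W$. Intersecting with finitely many more conjugates, we obtain an open subgroup $V_i\leq W$ normalized by $b_i$. Since $W/V_i$ is finite, a power of $b_i$ normalizes $W$. After passing to further powers, the $b_i$ normalize $W$ and commute modulo $W$. So $H=W\langle b_1\rangle\cdots\langle b_r\rangle$ is an open flat.

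Conjugation by $H$ has finite orbits on $G_1/W$. Hence $HgH/H$ is finite for $g\in G_1$, and $G_1$ commensurates $H$. For $g\in G$, each $gb_ig^{-1}$ is $G_1$-conjugate to some $b_j$, so it has a power in $H$. Thus $H\cap gHg^{-1}$ has finite index in $gHg^{-1}$.
\end{proof}

\section{From Gelfand pairs to Cartan decompositions}\label{sec:gel}

We use a consequence of the Gelfand property that passes to Levi quotients. Call $G$ \emph{coarsely commutative} if there is a compact set $D$ such that, for every $x\in G$, some compact set $C_x$ satisfies
\begin{equation}\label{eq:cc}
gx\in C_x\,g\,D\qquad\text{for all }g\in G.
\end{equation}
If $(G,K)$ is a Gelfand pair, we may enlarge $K$ to a compact open subgroup. Then $KgKxK=KxKgK$, so \eqref{eq:cc} holds with $D=K$ and $C_x=KxK$.

\begin{The}\label{thm:cc}
Every compactly generated coarsely commutative tdlc group has a Cartan decomposition.
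\end{The}

\subsection{Parabolic subgroups and Levi quotients}

\begin{Prop}\label{prop:ccpar}
If $G$ satisfies \eqref{eq:cc}, then for every $b\in G$ we have $G=P_bD$, and $L_b$ is coarsely commutative.
\end{Prop}

\begin{proof}
Fix a nonprincipal ultrafilter $\omega$ on the positive integers. Let $R\leq G\times G$ be the subgroup of pairs $(z,y)$ for which some sequence satisfies $\lim_\omega y_n=y$ and $\lim_\omega\alpha^n(y_n)=z$. It is invariant under $\alpha\times\alpha$. Let $U$ be tidy for $b$. For $(z,y)\in R$, we claim that
\begin{equation}\label{eq:R}
z\in U\ \Longrightarrow\ y\in U_{--},\qquad\quad y\in U\ \Longrightarrow\ z\in U_{++}\text{ and }y\in U_-.
\end{equation}
If $z\in U$, then $y_n\in\alpha^{-n}(U)\subset U_{--}\alpha^{-n}(U_+)$ along $\omega$. The groups $\alpha^{-n}(U_+)$ decrease to $U_0$ and $U_{--}$ is closed, so $y\in U_{--}$. Symmetrically, $y\in U$ implies $z\in U_{++}$. In that case write $y_n=u_n^+u_n^-$ with $u_n^\pm\in U_\pm$. Along $\omega$, the elements $\alpha^n(u_n^+)$ are bounded in the closed group $U_{++}$, so they lie in a fixed $\alpha^k(U_+)$. Hence $\lim_\omega u_n^+\in U_0$ and $y\in U_-$.

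Fix $x\in G$ and $l\in M$. For each $j\geq0$, apply \eqref{eq:cc} to $g=b^{n+j}l$ and take the limit in $n$ along $\omega$. We obtain $d_j\in D$ and $c_j\in C_x$ such that
$$(c_j,\alpha^j(y_j))\in R,\qquad\text{where }y_j=lxd_j^{-1}l^{-1}.$$
By compactness, there are $i<j$ with $c_i^{-1}c_j\in U$ and $y_i^{-1}y_j\in U$. Both $y_i$ and $y_j$ lie in the second projection of $R$. So \eqref{eq:R} gives $y_i^{-1}y_j\in U_-$ and $\alpha^i(y_i)^{-1}\alpha^j(y_j)\in U_{--}$. Therefore $\alpha^{j-i}(y_j)\in y_jU_{--}$, and $y_j\in P$ by Lemma~\ref{lem:closing}(i). Taking $l=1$, we get $x\in PD$.

Now assume also that $x\in M$, so that $d_j\in D\cap P$. Write $y_j=mv$ with $m\in M$ and $v\in\con(b)$, and put $m'=\lim_\omega\alpha^{n+j}(m)$. Then $(m',\alpha^j(y_j))\in R$, so $(c_j^{-1}m',1)\in R$. By \eqref{eq:R}, $m'$ belongs to $F=M\cap C_xU_{++}$. This set is bounded, because its image under the proper map $M\to L_{b^{-1}}$ is bounded. Since $\alpha$ has finite orbits on $M/U_0$, the set $C'=\bigcup_{k\in\zz}\alpha^k(FU_0)$ is compact and contains $m$. It does not depend on $l$. We have shown that, for every $l\in M$, some $d\in D\cap P$ satisfies $lx\in C'Nld$. This is \eqref{eq:cc} for $L$.
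\end{proof}

\subsection{The uniscalar case}

\begin{Lem}\label{lem:martin}
Let $G$ be compactly generated, uniscalar and coarsely commutative. Let $H$ be an open commensurated subgroup of infinite index. Then there are $b\in G$ and a continuous homomorphism $\psi:M_b\to\rr$ which vanishes on $H\cap M_b$ and satisfies $\psi(b)\neq0$.
\end{Lem}

\begin{proof}
The set $X=G/H$, with base point $o$, carries a $G$-invariant structure of an infinite, connected, locally finite graph. Let $\mathsf p$ be the operator of the simple random walk and $\Gamma=\sum_n2^{-n}\mathsf p^n$ its Green kernel at $2$. By Martin boundary theory \cite[\S7 and \S24]{Wo00}, there is a positive solution $u$ of $\mathsf pu=2u$ with two properties. It is \emph{minimal}: every nonnegative solution bounded by a multiple of $u$ is proportional to $u$. And it is a pointwise limit
$$u=\lim_n\Gamma(\cdot,y_n)/\Gamma(o,y_n)$$
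for some vertices $y_n=g_n^{-1}o$.

Let $x\in G$. By \eqref{eq:cc}, there are $h_n\in xD^{-1}$ with $g_nh_ng_n^{-1}\in C_x$. Along a subsequence, $h_n\to h\in xD^{-1}$. The distance from $h_n^{-1}y_n$ to $y_n$ is bounded. So Harnack's inequality gives a constant $\kappa$ with
$$\Gamma(h_nz,y_n)=\Gamma(z,h_n^{-1}y_n)\leq\kappa\,\Gamma(z,y_n)\qquad\text{for all }z\in X.$$
Hence $u\circ h\leq\kappa u$, and $u\circ h$ is proportional to $u$. So the closed subgroup $Q=\{h\mid u\circ h=\chi(h)u\text{ for some }\chi(h)>0\}$ satisfies $G=QD$. If $\chi$ were trivial, then $u$ would take finitely many values, which contradicts $\mathsf pu=2u$ at a maximum. Pick $b\in Q$ with $\chi(b)\neq1$.

By Proposition~\ref{prop:ccpar}, $M=M_b$ is open of finite index. The groups $M$ and $Q\cap M$ are unimodular, so the compact space $M/(Q\cap M)$ has an invariant probability measure $\nu$. For $g\in M$, put
$$\psi(g)=\int_{M/(Q\cap M)}\log\frac{u(x^{-1}go)}{u(x^{-1}o)}\,d\nu(x).$$
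Invariance of $\nu$ shows that $\psi$ is a homomorphism. It vanishes on the open subgroup $H\cap M$. We have $u(x^{-1}b^no)=\chi(b)^nu(b^{-n}x^{-1}b^no)$, and $b^{-n}x^{-1}b^n$ stays bounded when $x$ ranges over a compact subset of $M$. So $\psi(b^n)=n\log\chi(b)+O(1)$, and $\psi(b)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cc}]
Proposition~\ref{prop:ccpar} gives (P1) and (P2) for the class of compactly generated coarsely commutative groups. To check (P3), let $G$ be uniscalar, and assume $1\in D$. For an open subgroup $G_1$ of finite index, let $\beta(G_1)$ be the dimension of the space $\Hom(G_1,\rr)$ of continuous homomorphisms.

We first show that $\beta$ is bounded. We may assume that $G_1$ is normal. The finite group $G/G_1$ acts on $\Hom(G_1,\rr)^*$. Let $G_2\leq G$ be the kernel of this action. The image of $G_1$ in $\Hom(G_1,\rr)^*$ is a lattice, so some $b\in G_1$ has an image whose stabilizer is exactly $G_2$. An element $x\in M_b$ fixes this image, since $xb^nx^{-1}b^{-n}$ is bounded. Hence $G=M_bD=G_2D$, and $G_2$ is generated by $G_2\cap DSD^{-1}$. Homomorphisms to $\rr$ vanish on $G_2\cap K$, so $\beta(G_2)\leq|DSD^{-1}K/K|$. By transfer, $\beta(G_1)\leq\beta(G_2)$.

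Now choose $G_1$ with $d=\beta(G_1)$ maximal, and $b_1,\ldots,b_d\in G_1$ whose images form a basis of $\Hom(G_1,\rr)^*$. Let $H$ be given by Lemma~\ref{lem:comm}. If $H$ had infinite index, Lemma~\ref{lem:martin} would provide $b$ and $\psi$. The restriction of $\psi$ to $G_1\cap M_b$ is nonzero and vanishes on powers of the $b_i$. So $\beta(G_1\cap M_b)>d$, which is impossible. This proves (P3), and Theorem~\ref{thm:crit} applies.
\end{proof}

\section{From Cartan decompositions to uniform admissibility}\label{sec:adm}

Our aim here is the implication (ii)$\Rightarrow$(i) of Theorem~\ref{thm:B}.

\begin{The}\label{thm:adm}
A group with a Cartan decomposition $G=CAC$ is uniformly admissible.
\end{The}

Bernstein's argument requires small subgroups that are both tidy and normalized by $C$. These need not be available. We therefore let the commuting operators live at a deeper level than the Hecke algebra under study, and then compare the levels.

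\subsection{Commutative pieces of the Hecke algebra}
For an algebra $\A$ with a chosen finite generating set, let $\A(n)$ be the span of the products of at most $n$ generators.

\begin{Prop}\label{prop:pieces}
For every compact open subgroup $V$, there are finitely many triples $(W_i,\A_i,y_i)$ with the following property. Here $W_i$ is a compact open subgroup, $\A_i\subset\H_{W_i}$ is a finitely generated commutative unital subalgebra, and $y_i\in e_{W_i}\H e_V$. For every compact open subgroup $V'$, there are a finite set $\X\subset\H$ and an integer $\kappa$ such that
\begin{equation}\label{eq:pieces}
e_{V'}\,g\,e_V\in\sum_i\sum_{x\in\X}x\,\A_i(\kappa n)\,y_i\qquad\text{for all }n\geq1\text{ and }g\in S^n.
\end{equation}
\end{Prop}

It is essential that the triples do not depend on $V'$.

\begin{proof}
Let $U$ be tidy for all elements of $A$, and put $B=A_0\bigcap_{a\in A}aUa^{-1}$. This compact group is normalized by $A$ and contains $\nub(a)$ for every $a\in A$. For $\sigma\in\widehat B$, let $e_\sigma$ be the corresponding central idempotent of $B$, let $B_\sigma=\ker\sigma$, and let $A_\sigma$ be the stabilizer of $\sigma$ in $A$. Choose a compact open subgroup $V_0$, normalized by $B$, with $V_0\leq cVc^{-1}$ for all $c\in C$. Let $\Sigma$ be the finite set of $\sigma\in\widehat B$ that are trivial on $B\cap V_0$. Then
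\begin{equation}\label{eq:sigma}
ce_V=\sum_{\sigma\in\Sigma}e_\sigma ce_V\qquad(c\in C).
\end{equation}
Each $e_\sigma ce_V$ is left invariant under $V_0B_\sigma$, and only finitely many such measures occur. In Steps 1 and 2, we fix $\sigma\in\Sigma$.

\smallskip\noindent\textbf{Step 1: commuting operators.} The group $A_\sigma B/B_\sigma$ is finitely generated and has a finite commutator subgroup, so its center has finite index. We can thus choose $a_1,\ldots,a_k\in A_\sigma$ which commute modulo $B_\sigma$ and map to a basis of a finite index subgroup of $A_\sigma/A_0$. Write $a^\lambda=a_1^{\lambda_1}\cdots a_k^{\lambda_k}$ for $\lambda\in\zz^k$. By Fact~\ref{fact:flat} and Gordan's lemma, $\zz^k$ is a finite union of finitely generated monoids $\Lambda$ on which $\lambda\mapsto s(a^\lambda)$ is multiplicative. We may assume that each lies in an orthant.

The group $\nub(a^\lambda)\cap B_\sigma$ is open in $\nub(a^\lambda)$ and normalized by $a^\lambda$. So $\nub(a^\lambda)\leq B_\sigma$. By Fact~\ref{fact:tidy}(iii), any compact open subgroup $W\geq B_\sigma$ becomes tidy for $a^\lambda$ after it is intersected with finitely many of its conjugates by powers of $a^\lambda$. If $W$ was tidy for $a^{\lambda'}$, then so are these conjugates, because the $a_j$ commute modulo $B_\sigma$. Hence so is their intersection. Starting from $V_0B_\sigma$, we obtain in finitely many steps a subgroup $W$, with $B_\sigma\leq W\leq V_0B_\sigma$, that is tidy for the generators of all the monoids $\Lambda$.

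Let $\lambda=\nu_1+\cdots+\nu_r$ be a sum of generators of $\Lambda$. The set $Wa^{\nu_1}W\cdots Wa^{\nu_r}W$ has at most $\prod_js(a^{\nu_j})=s(a^\lambda)$ left cosets of $W$. It contains $Wa^\lambda W$, which has at least that many. So the two sets are equal, and $W$ is tidy for $a^\lambda$. A double coset carries a unique bi-invariant probability measure. Therefore
$$T(\lambda)=e_Wa^\lambda e_W$$
is multiplicative on $\Lambda$, and $T(\Lambda)$ spans a finitely generated commutative algebra. Our triples are the $(W,\operatorname{span}T(\Lambda),e_\sigma ce_V)$, as $\sigma$, $\Lambda$ and $c$ vary.

\smallskip\noindent\textbf{Step 2: change of level.} Let $W'$ be an open subgroup with $B_\sigma\leq W'\leq W$. For $\lambda\in\Lambda$, put
$$f(\lambda)=\frac{|W'a^\lambda W/W|}{s(a^\lambda)}=\frac{[W\cap a^\lambda Wa^{-\lambda}:W'\cap a^\lambda Wa^{-\lambda}]}{[W:W']}.$$
This function takes finitely many values. For $\lambda,\lambda'\in\Lambda$ we have $W'a^{\lambda+\lambda'}W\subset W'a^\lambda Wa^{\lambda'}W$. If $f(\lambda+\lambda')=f(\lambda)$, then counting cosets shows that these sets are equal. In that case,
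$$e_{W'}a^{\lambda+\lambda'}e_W=e_{W'}a^\lambda e_W\,T(\lambda').$$
Apply Dickson's lemma to each level set of $f$. We get a finite set $F\subset\Lambda$ such that every $e_{W'}a^\lambda e_W$, $\lambda\in\Lambda$, equals $e_{W'}a^{\lambda_0}e_WT(\lambda')$ for some $\lambda_0\in F$ and $\lambda'=\lambda-\lambda_0\in\Lambda$.

\smallskip\noindent\textbf{Step 3: conclusion.} Write $g\in S^n$ as $c'ac$ with $c,c'\in C$ and $a\in A$. Since $A$ is undistorted, $a$ has length $O(n)$ in $A$. By \eqref{eq:sigma}, it suffices to treat $e_{V'}c'ay$ with $y=e_\sigma ce_V$.

For all but finitely many $\tau\in\widehat B$, we have $e_{V'}c'e_\tau=0$ for every $c'\in C$. Since $ae_\sigma=e_{a\sigma}a$, our term vanishes unless $a$ lies in one of finitely many cosets of $A_\sigma$. In that case $c'a=c_1a^\lambda$, where $c_1$ lies in a fixed compact set and $|\lambda|=O(n)$. So
$$e_{V'}c'ay=(e_{V'}c_1e_{B_\sigma})\,a^\lambda e_Wy.$$
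The measure in parentheses takes finitely many values, all right invariant under some open subgroup $W'$ with $B_\sigma\leq W'\leq W$. Step~2 now gives \eqref{eq:pieces}.
\end{proof}

Fix $V$ and the triples $(W_i,\A_i,y_i)$, and put $V_1=V\cap\bigcap_iW_i$. Apply the proposition again with $V=V'=V_1$. We obtain triples $(W_j',\A_j',y_j')$, a finite set $\X'$ and an integer $\kappa'$ with
\begin{equation}\label{eq:second}
e_{V_1}ge_{V_1}\in\sum_j\sum_{x\in\X'}x\,\A_j'(\kappa'n)\,y_j'\qquad(g\in S^n).
\end{equation}

\subsection{Admissibility}
We recall the standard properties of Hilbert functions. Let $\A$ be a finitely generated commutative algebra, and let $Y=\A E$ be a module with $\dim E<\infty$. Then $\dim\A(n)E$ is eventually a polynomial in $n$, whose degree is the Krull dimension of $Y$. If this dimension is at most $\delta$, then
$$e_\delta(Y):=\lim_n\frac{\delta!}{n^\delta}\dim\A(n)E=\sum_{\mathfrak p}\operatorname{length}(Y_{\mathfrak p})\,e_\delta(\A/\mathfrak p),$$
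where $\mathfrak p$ ranges over the primes of dimension $\delta$, and $e_\delta(\A/\mathfrak p)\geq1$. The module $\A/\Ann Y$ has the same Krull dimension as $Y$. Its localization at $\mathfrak p$ embeds in $\operatorname{End}(Y_{\mathfrak p})$, so it has length at most $\operatorname{length}(Y_{\mathfrak p})^2$. Hence
\begin{equation}\label{eq:mult}
e_\delta(\A/\Ann Y)\leq e_\delta(Y)^2.
\end{equation}

\begin{Prop}\label{prop:adm}
Every irreducible smooth representation $\pi$ of $G$ is admissible.
\end{Prop}

\begin{proof}
Choose $V$ and a nonzero $v\in\pi^V$. For $W$ compact open, put
$$\gamma_W(n)=\dim\operatorname{span}\{e_Wgv\mid g\in S^n\}.$$
These spans exhaust $\pi^W$. Let $\delta$ be the largest Krull dimension of the modules $\A_iy_iv$. By \eqref{eq:pieces}, $\gamma_W(n)=O(n^\delta)$ for every $W$. If $\delta=0$, we are done. Suppose that $\delta\geq1$. Since $\A_iy_iv\subset\pi^{V_1}$, there is $\varepsilon>0$ with $\gamma_{V_1}(n)\geq\varepsilon n^\delta$ for large $n$. In particular, $\pi^{V_1}$ is infinite dimensional.

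Let $E\subset\pi^{V_1}$ have a basis $v_1,\ldots,v_r$. By Jacobson's density theorem, there are $h_k\in\H_{V_1}$ with $h_kv_k=v$ and $h_kv_l=0$ for $l\neq k$. They are supported in some $S^{n_0}$. The restrictions to $E$ of the operators $e_{V_1}gh_k$, for $g\in S^n$ and $k\leq r$, span a space of dimension $r\gamma_{V_1}(n)$. By \eqref{eq:second},
\begin{equation}\label{eq:count}
r\gamma_{V_1}(n)\leq|\X'|\sum_j\dim\bigl(\A_j'(\kappa'(n+n_0))\big|_{y_j'E}\bigr).
\end{equation}

Put $Y_j=\A_j'y_j'E\subset\pi^{W_j'}$. We have $\dim\A_j'(n)y_j'E\leq\gamma_{W_j'}(cn+n_1)$, where only $n_1$ depends on $E$. So $Y_j$ has Krull dimension at most $\delta$, and $e_\delta(Y_j)$ is bounded independently of $E$. By commutativity, an element of $\A_j'$ that kills $y_j'E$ kills $Y_j$. So the $j$th term in \eqref{eq:count} is a Hilbert function of $\A_j'/\Ann Y_j$. Divide \eqref{eq:count} by $n^\delta$ and let $n\to\infty$. By \eqref{eq:mult}, $r\varepsilon$ is bounded independently of $E$. This contradicts $\dim\pi^{V_1}=\infty$.
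\end{proof}

\subsection{Proof of Theorem~\ref{thm:adm}}

\begin{proof}
Fix $V$, and let $\pi$ be irreducible and smooth with $\pi^V\neq0$. By Proposition~\ref{prop:adm}, $m=\dim\pi^{V_1}$ is finite. For every $V'$, the space $\pi^{V'}$ is spanned by the $e_{V'}g\pi^V$. So \eqref{eq:pieces} gives $\pi^{V'}\subset\sum_{x\in\X}x\pi^{V_1}$, and $\dim\pi^{V'}\leq|\X|m$. In particular, $\dim\pi^{W_j'}\leq c_1m$ for all $j$, with $c_1$ independent of $\pi$.

By Burnside's theorem, $\H_{V_1}$ maps onto $\operatorname{End}(\pi^{V_1})$. Then \eqref{eq:second} and Fact~\ref{fact:alg}(i) give
$$m^2\leq|\X'|\sum_j\dim\bigl(\A_j'\big|_{\pi^{W_j'}}\bigr)\leq c_2m^{2-\eta},$$
where $c_2$ and $\eta>0$ are independent of $\pi$. So $\dim\pi^V\leq m\leq c_2^{1/\eta}$, and Lemma~\ref{lem:pi} concludes.
\end{proof}

\section{From uniform admissibility to Cartan decompositions}\label{sec:conv}

It remains to prove the converse.

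\begin{The}\label{thm:conv}
The class of compactly generated uniformly admissible tdlc groups satisfies \textup{(P1)}, \textup{(P2)} and \textup{(P3)}.
\end{The}

In the next three subsections, $G$ belongs to this class and $m=\sup_\pi\dim\pi^K$.

\subsection{A module attached to a parabolic subgroup}
Let $U$ be tidy for $b\in G$, and put $Q=U_{--}$. Let $\W$ be the space of compactly supported measures on $G/Q$ that are invariant under some open subgroup. The group $G$ acts on $\W$ on the left. The element $b$ acts on the right, since it normalizes $Q$. As $Q$ is an increasing union of compact open subgroups, $G/Q$ has an invariant measure, and $\W$ embeds in the unitary representation $\mathrm L^2(G/Q)$.

Let $\C$ be the space of finitely supported $U_0$-invariant measures on the discrete set $P/Q$. It is the regular module of the Hecke algebra of $L$ relative to $Q/N$.

\begin{Lem}\label{lem:transfer}
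\leavevmode
\begin{enumerate}[\rm (i)]
\item The map $c\mapsto e_Uc$ is a bijection from $\C$ onto the set of $U$-invariant elements of $\W$ supported in $UP/Q$.
\item Let $\phi$ be a compactly supported measure on $P$ and $c\in\C$. For all sufficiently large and divisible $n$,
$$e_U\,\phi\,b^{-n}\,(e_Uc)\,b^n=e_U\phi c.$$
\item If $\xi\in\W$ satisfies $e_Ub^{-n}\xi b^n=\xi$ for some $n\geq1$, then $\xi\in e_U\C$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) We have $U\cap P=U_-\subset U_0N$, and $N$ acts trivially on $P/Q$. So the $U$-orbits in $UP/Q$ correspond to the $U_0$-orbits in $P/Q$.

(ii) We have $e_Uc=e_{U_+}c$, and $b^{-n}cb^n=c$ for divisible $n$. So the left side equals $e_U\phi\,e_{\alpha^{-n}(U_+)}c$. The measure $e_U\phi$ is right invariant under some open subgroup $O$, and $\alpha^{-n}(U_+)\subset OU_0$ for large $n$. As $c$ is $U_0$-invariant, the formula follows.

(iii) The map $\Theta\xi=e_Ub^{-n}\xi b^n$ is the transition operator of a Markov chain on the countable set $U\backslash G/Q$. If $\Theta\xi=\xi$, then $|\xi|\leq\Theta|\xi|$. The total masses agree, so $|\xi|$ is a finite invariant measure. Hence every state $UxQ$ in its support returns to itself with positive probability, say in $k$ steps. By Fact~\ref{fact:tidy}(i), $\Theta^k\zeta=e_Ub^{-nk}\zeta b^{nk}$ for $U$-invariant $\zeta$. So $\alpha^{-nk}(Ux)$ meets $UxQ$, and $x\in UP$ by Lemma~\ref{lem:closing}(ii).
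\end{proof}

\begin{Prop}\label{prop:P2}
For every $b\in G$, the group $L_b$ is uniformly admissible.
\end{Prop}

\begin{proof}
Let $U$ be tidy, and choose $k$ such that $\St_{2k}$ vanishes on $\H_U$. Let $\phi_1,\ldots,\phi_{2k}$ be compactly supported $U_-$-bi-invariant measures on $P$, and let $c\in\C$. The identity $\St_{2k}=0$ holds for the operators $\xi\mapsto(e_U\phi_ib^{-n}e_U)\xi b^n$, because right translation commutes with $\H_U$. Apply it to $e_Uc$, and use Lemma~\ref{lem:transfer}(ii) for the finitely many vectors that occur. We get $\St_{2k}(\phi_1,\ldots,\phi_{2k})c=0$. So the Hecke algebra of $L$ relative to $Q/N$ satisfies $\St_{2k}=0$. The subgroups $Q/N$ form a basis of identity neighborhoods, so Lemma~\ref{lem:pi} concludes.
\end{proof}

\subsection{Cocompactness of parabolic subgroups}
The idea is that $\mu$ satisfies a Cayley--Hamilton relation with central coefficients, while central elements cannot enlarge supports in $G/P$. The leading coefficient of this relation may be a zero divisor, and a minimality argument deals with this.

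\begin{Prop}\label{prop:P1}
For every $b\in G$, we have $G=S^mP_b$.
\end{Prop}

\begin{proof}
Choose a tidy $U\subset K\nub(b)$, so that $UP\subset KP$, and put $V=U\cap K$. For a nonzero positive $c\in\C$, let $\W_c$ be the $\H_V$-module generated by the vectors $e_Ucb^n$, $n\in\zz$. Let $\B_c$ be the image of $\H_V$ in $\operatorname{End}(\W_c)$. It is nonzero, and semiprimitive by \eqref{eq:semi}. By Lemma~\ref{lem:pi}, its simple modules have bounded dimension. Let $k(c)$ be the largest of these dimensions, and choose $c$ with $k=k(c)$ minimal.

\smallskip\noindent\textbf{Step 1: a relation for $\mu$.} Let $h\in\B_c$ be any value of the polynomial $f_k$ from Fact~\ref{fact:alg}(ii). It acts as a scalar on each simple module, so it is central. By \eqref{eq:trace}, for each $i$ there is a central element of $\B_c$ acting on every simple module as $h\Tr(\mu^i)$.

On a simple module, $\mu=e_K\mu e_K$ has rank at most $m$. By the Cayley--Hamilton theorem and Newton's identities, it satisfies $\mu^{m+1}=\sum_{j=1}^mq_j\mu^j$, where the $q_j$ are universal polynomials of degree at most $m$ in $\Tr(\mu),\ldots,\Tr(\mu^m)$. Hence there are central elements $h_j\in\B_c$ with
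$$\mu^{m+1}h^m=\sum_{j=1}^m\mu^jh_j.$$

By Lemma~\ref{lem:transfer}(ii), $e_Uc$ is fixed by $\xi\mapsto e_Ub^{-n}\xi b^n$ for some $n$. So is its image under any central element of $\B_c$. By Lemma~\ref{lem:transfer}(iii), we have $h_je_Uc\in e_U\C$, and $h^me_Uc=e_Uc_h$ for some $c_h\in\C$. Therefore
\begin{equation}\label{eq:support}
\mu^{m+1}e_Uc_h\ \text{ is supported in }S^mUP/Q=S^mP/Q.
\end{equation}

\smallskip\noindent\textbf{Step 2: descent.} Suppose that $G\neq S^mP$, and pick $x\in S^{m+1}\setminus S^mP$. The restriction of $\mu^{m+1}e_U$ to $KxP$ has the form $e_Kx\phi$. Here $\phi$ is a nonzero positive compactly supported measure on $P$, left invariant under $P\cap x^{-1}Kx$, and independent of $h$. The set $KxP$ is disjoint from $S^mP$. So \eqref{eq:support} gives $e_Kx\phi c_h=0$, and hence $\phi c_h=0$.

Put $c'=e_{U_-}\phi c$, a nonzero positive element of $\C$. For large and divisible $n$, Lemma~\ref{lem:transfer}(ii) gives
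$$e_Uc'=(e_U\phi b^{-n}e_U)(e_Uc)b^n\in\W_c.$$
Since $h$ is central, it also gives
$$h^me_Uc'=(e_U\phi b^{-n}e_U)(e_Uc_h)b^n=e_U\phi c_h=0.$$
So $\B_{c'}$ is a quotient of $\B_c$ in which the central element $h$ is nilpotent. As $\B_{c'}$ is semiprimitive, the image of $h$ is zero. This holds for every value $h$, so $f_k$ vanishes on $\B_{c'}$. Hence $k(c')<k$, contradicting the choice of $c$.
\end{proof}

\subsection{The uniscalar case}

\begin{Prop}\label{prop:P3}
If $G$ is uniscalar, then it has an open flat of finite index.
\end{Prop}

\begin{proof}
Cover $S^m$ by finitely many cosets $g_iW_i$, where $g_i$ normalizes the compact open subgroup $W_i$. By Proposition~\ref{prop:P1} and Lemma~\ref{lem:comm}, some commensurated open flat $H$ contains a positive power of each $g_i$. Let $G'$ be the closure of the image of $G$ in $\operatorname{Sym}(G/H)$, and $\iota:G\to G'$ the natural map. Then $G'$ is tdlc, and the stabilizer of the base point is compact and open. It suffices to show that $G'$ is compact. Irreducible unitary representations of $G'$ pull back to irreducible representations of $G$, so $G'$ is uniformly admissible.

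Each group $\iota(\langle g_i\rangle W_i)$ is relatively compact, so it lies in a compact open subgroup $C_i\leq G'$. Choose a compact open subgroup $O\leq G'$, normalized by $\iota(K)$, so small that $S'=O\iota(S)O$ satisfies $(S')^m\subset\bigcup_iC_i$. Put $K'=O\iota(K)$. Then $\dim\pi^{K'}\leq m$ for every irreducible unitary representation $\pi$ of $G'$. Let $\mu'$ be a symmetric $K'$-bi-invariant probability measure with support $S'$.

For $1\leq j\leq m$, write $(\mu')^j$ as a sum of locally constant measures, each supported in some $C_i$. Then $\Tr\pi((\mu')^j)$ is a fixed linear combination of the multiplicities in $\pi$ of finitely many irreducible representations of the groups $C_i$. By uniform admissibility, these multiplicities are bounded. So the first $m$ power sums of the eigenvalues of $\pi(\mu')$ take finitely many values as $\pi$ varies. Since $\pi(\mu')$ is self-adjoint of rank at most $m$, a single nonzero polynomial annihilates all the $\pi(\mu')$. It then annihilates $\mu'$. Comparing supports, we get $(S')^{n+1}=(S')^n$ for some $n$. As $S'$ generates $G'$, this group is compact.
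\end{proof}

Proposition~\ref{prop:P1} gives (P1) by taking inverses, and shows that $P_b$ and $L_b$ are compactly generated. With Propositions~\ref{prop:P2} and~\ref{prop:P3}, this proves Theorem~\ref{thm:conv}.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The group $G$ is coarsely commutative. It has a Cartan decomposition by Theorem~\ref{thm:cc}, so it is uniformly admissible by Theorem~\ref{thm:adm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Theorem~\ref{thm:adm} gives (ii)$\Rightarrow$(i), and Proposition~\ref{prop:adm} gives the statement on smooth representations. Theorems~\ref{thm:conv} and~\ref{thm:crit} give (i)$\Rightarrow$(ii) and the cocompact amenable subgroup.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
(i) By the elementary reduction in \cite[Lemma~2.1]{HM26}, either $G$ is finite or virtually cyclic, in which case Theorem~\ref{thm:B} applies, or the tree may be assumed thick. In the latter case, vertex stabilizers are transitive on spheres \cite[Lemma~3.1.1]{BM00}. So $G$ acts cocompactly and is compactly generated. For a vertex stabilizer $K$, we have $g^{-1}\in KgK$ for all $g$. Hence $(G,K)$ is a Gelfand pair, and Theorem~\ref{thm:A} applies.

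(ii) Let $I$ be the stabilizer of a chamber and $N$ the stabilizer of an apartment containing it. Strong transitivity gives $G=INI$. The elements of $N$ acting on the apartment by translations form a flat of finite index in $N$. It is undistorted because apartments are isometrically embedded. So Theorem~\ref{thm:B} applies.
\end{proof}

\end{document}
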